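\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hmargin=1in,vmargin=.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\BA}{\bm{A}}\newcommand{\BC}{\bm{C}}\newcommand{\BD}{\bm{D}}
\newcommand{\BE}{\bm{E}}\newcommand{\BF}{\bm{F}}\newcommand{\BG}{\bm{G}}
\newcommand{\BJ}{\bm{J}}\newcommand{\BM}{\bm{M}}\newcommand{\BP}{\bm{P}}
\newcommand{\BR}{\bm{R}}\newcommand{\BT}{\bm{T}}\newcommand{\BW}{\bm{W}}
\newcommand{\BX}{\bm{X}}\newcommand{\BY}{\bm{Y}}\newcommand{\I}{\bm{I}}
\newcommand{\BPi}{\bm{\Pi}}\newcommand{\BDelta}{\bm{\Delta}}
\newcommand{\bx}{\bm{x}}\newcommand{\bu}{\bm{u}}\newcommand{\bv}{\bm{v}}\newcommand{\bw}{\bm{w}}
\newcommand{\E}{\mathbb{E}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cH}{\mathcal{H}}
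\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\lag}{\langle}\newcommand{\rag}{\rangle}\newcommand{\eps}{\epsilon}
\newcommand{\Se}{\Sigma_{\mathrm{ent}}}\newcommand{\Sm}{\Sigma_{\mathrm{mat}}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\VEC}{vec}\DeclareMathOperator{\SDR}{SDR}
\DeclareMathOperator{\aut}{aut}

\begin{document}
\title{\bf The Sharp Threshold for Exactness of the SDP Relaxation\\ of Random Quadratic Assignment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the standard semidefinite relaxation (SDR) of the quadratic assignment problem recovers a hidden permutation, for correlated Gaussian Wigner matrices and for dense correlated Erd\H{o}s--R\'enyi graphs. There is a critical correlation $\rho_*\in(0,1)$ that does not depend on the dimension $n$. If the correlation $\rho$ exceeds $\rho_*$, then with high probability the hidden permutation is the unique solution of the SDR. If $\rho<\rho_*$, every solution has vanishing overlap with it. The optimal value is $(\max\{\rho,\rho_*\}+o(1))n^2$. We express $\rho_*$ as the value of a convex program over pairs of series-parallel networks, with one positivity constraint from classical probability and one from free probability. In the Wigner model the critical noise level lies between $0.27$ and $2$, whereas the earlier guarantee for exactness required noise below $n^{-4}$. The main tool is a Haagerup-type norm inequality for tensor products of graph matrices.
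\end{abstract}

\section{Introduction}

How much noise can be added to a symmetric matrix before a convex program can no longer undo a relabeling of its rows and columns? The optimization problem behind this question is the quadratic assignment problem (QAP),
\begin{equation}\label{def:qap}
\max_{\BPi}~\lag \BA\BPi,\BPi\BC\rag ,
\end{equation}
where $\BA$ and $\BC$ are symmetric $n\times n$ matrices and $\BPi$ ranges over permutation matrices. It is NP-hard, and it includes graph matching. In its basic random model, $\BA$ is a Gaussian Wigner matrix and $\BC$ is a relabeling of $\BA+\sigma\bm{Z}$, with $\bm{Z}$ an independent copy of $\BA$. The maximizer of~\eqref{def:qap} is the hidden permutation for $\sigma^2$ up to about $n/(4\log n)$~\cite{G22,WXY22}. Specially designed polynomial-time algorithms find that permutation at constant noise, for Gaussian matrices and for Erd\H{o}s--R\'enyi graphs~\cite{DL22,DL23,MWXY23}. They do not certify that their output solves~\eqref{def:qap}.

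Much less is known about convex relaxations. The relaxation to doubly stochastic matrices is exact for generic noiseless data~\cite{ABK15}, but noise destroys its exactness~\cite{LFF16}. Its solution stays close to the hidden permutation until $\sigma$ reaches $n^{-1/2+o(1)}$~\cite{VWM25,MVVW26}. A regularized version, followed by rounding, succeeds for $\sigma\lesssim1/\log n$~\cite{FMWX23}.

The semidefinite relaxation (SDR) of Zhao, Karisch, Rendl and Wolkowicz, taken with nonnegativity constraints~\cite{ZKRW98,PR09}, is far stronger in practice. Ling~\cite{L24} gave a deterministic condition for its exactness in terms of the eigenvalue gaps of $\BA$. For the Wigner model he derived from it the range $\sigma\lesssim 1/(n^4\log n)$, while his experiments showed exactness up to $\sigma\approx0.6$. He asked for a theory that agrees with these experiments, and for the right notion of signal-to-noise ratio. Chen and Soh~\cite{CS24} gave other deterministic conditions, in the form of linear inequalities. We address the following question.
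\[
\text{\em At precisely what noise level does the SDR stop being exact, and what happens beyond it?}
\]

We show that there is a sharp threshold at a constant noise level, and we give a variational formula for it. The relevant signal-to-noise ratio compares the objective value of the hidden permutation with the value of the SDR on two \emph{independent} matrices. If this ratio is above one, the SDR is exact. If it is below one, the solution puts almost no weight on the hidden permutation.

Our proof does not construct a dual certificate. It describes the large-$n$ limit of the feasible set through graph matrices~\cite{AMP} indexed by series-parallel networks. These matrices multiply entrywise like Hermite polynomials, and they multiply as matrices like free Wick products. Related structures appear in~\cite{M11,FM19,JP24}. The closest work in method is that of Potechin and Xu~\cite{PX26}. They determine the Lov\'asz number of $G(n,1/2)$ by building an explicit solution from graph matrices that satisfy a form of free independence.

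We do not know an explicit solution for the QAP. What replaces it is a norm bound for arbitrary linear combinations of tensor products of graph matrices, with no logarithmic factor and only a polynomial loss in the degree (Lemma~\ref{lem:norm}). The bound is modeled on Haagerup's inequality~\cite{H79}, and our use of it follows the idea that tempered states are almost square-summable~\cite{CHH88}. To prove it we let a random matrix act on a Fock-type space, a viewpoint developed for matrix concentration in~\cite{BKNPW26}.

\subsection{Notation}

We write $\I$ for the identity, $\BJ$ for the $n\times n$ all-ones matrix, $\otimes$ for the Kronecker product and $\circ$ for the entrywise product. For matrices, $\|\cdot\|$ is the operator norm and $\lag\cdot,\cdot\rag$ is the trace inner product. If $\BX$ is $n^2\times n^2$, then $X_{ik,jl}$ is the $(k,l)$ entry of its $n\times n$ block $\BX_{ij}$. Thus $(\BC\otimes\BA)_{ik,jl}=C_{ij}A_{kl}$. The letter $K$ denotes a constant that does not depend on $n$ and may change from line to line.

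\subsection{Organization}

Section~\ref{s:main} defines the relaxation and the threshold and states the two main theorems. They are proved in Sections~\ref{s:proof} and~\ref{s:proof2}. The appendix proves the product rules for graph matrices.

\section{Preliminaries and main results}\label{s:main}

By symmetry we take the hidden permutation to be the identity, and we set $\bx=\VEC(\I)$. The matrices $\BA$ and $\BC$ are symmetric with zero diagonal. The pairs $(A_{ij},C_{ij})$, $i<j$, are independent and identically distributed. Both coordinates have a law $\mu$ with mean $0$ and variance $1$, and their correlation $\rho\in[0,1]$ is fixed. We treat two models.
\begin{itemize}
\item[(G)] The pair is jointly Gaussian.
\item[(ER)] $\mu$ is the law of $(B-p)/\sqrt{p(1-p)}$, where $B$ is Bernoulli$(p)$ and $p\in(0,1)$ is fixed.
\end{itemize}

\subsection{Convex relaxation}

Replacing $\VEC(\BPi)\VEC(\BPi)^\top$ by a matrix variable gives
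\begin{equation}\label{def:sdr}
\begin{aligned}
\SDR(\BA,\BC)=\max\quad&\lag\BC\otimes\BA,\BX\rag\\
\text{s.t.}\quad&\BX\succeq0,\quad\BX\geq0,\\
&\Tr\BX_{ij}=\delta_{ij},\quad\lag\BX_{ij},\BJ\rag=1\quad\text{for all }i,j,\\
&\textstyle\sum_i\BX_{ii}=\I,\quad\sum_{i,j}\BX_{ij}=\BJ.
\end{aligned}
\end{equation}
This is the first relaxation in~\cite{L24}. On the feasible set, the least squares cost used there equals a constant minus twice our objective.

Write a feasible $\BX$ as a Gram matrix, $X_{ik,jl}=\lag\bv_{ik},\bv_{jl}\rag$. Nonnegativity and the constraints on $\Tr\BX_{ij}$ and $\sum_i\BX_{ii}$ force
\begin{equation}\label{eq:orth}
\lag\bv_{ik},\bv_{jl}\rag=0\quad\text{if exactly one of $i=j$ and $k=l$ holds.}
\end{equation}
The other two constraints imply that all the sums $\sum_k\bv_{ik}$ and $\sum_i\bv_{ik}$ equal one unit vector $\bv_0$. Hence $\lag\bv_0,\bv_{ik}\rag=\|\bv_{ik}\|^2$, and these numbers form a doubly stochastic matrix. The extra constraints of the second relaxation in~\cite{L24} therefore hold automatically, so our results cover both. We measure recovery by the \emph{overlap}
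\[
\ov(\BX)=\frac1n\sum_iX_{ii,ii}\in[0,1].
\]
It equals $1$ only for $\BX=\bx\bx^\top$, and it is at least the correlation $\bx^\top\BX\bx/n^2$ used in~\cite{L24}.

\subsection{Networks and the threshold}

A \emph{network} is a multigraph with two terminals, a source and a sink, that is built from the single edge $e$ by series and parallel compositions. We identify networks that are isomorphic by a map preserving each terminal. Let $\cN$ be the set of all networks in model (G), and of those without multiple edges in model (ER). We write $|g|$ for the number of edges of $g$, and $g^\top$ for $g$ with its terminals exchanged. We also allow a trivial network $1\notin\cN$, which is a single vertex serving as both terminals. Let $\cA$ be the real span of $\cN\cup\{1\}$, with this set as an orthonormal basis. It carries two products.

\paragraph{Entrywise product.} A \emph{strand} is an element of $\cN$ that is not a parallel composition. Every network is the parallel composition of a unique multiset of strands. Let $\xi=(\xi_s)$ be independent random variables indexed by strands, with $\xi_e\sim\mu$ and all others standard Gaussian. If $g$ contains the strand $s$ exactly $k_s$ times, put
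\[
g(\xi)=\prod_sH_{k_s}(\xi_s),
\]
where the $H_k$ are the orthonormal Hermite polynomials. This identifies $\cA$ isometrically with the polynomials in $\xi$. We write $\circ$ for the pointwise product.

\paragraph{Matrix product.} A \emph{letter} is an element of $\cN$ that is not a series composition. Writing series composition as concatenation, every network is a unique word in the letters, and $1$ is the empty word. Put
\begin{equation}\label{def:free}
g\cdot h=\sum_{g=g'w,\ h=w^\top h'}g'h',
\end{equation}
where the words $g',h',w$ may be empty. For example, $e\cdot e=ee+1$. This is the associative product of free Wick polynomials~\cite{BKS97}.

\medskip
Let $\cB=\cA\otimes\cA$, with both products and $\top$ acting on each factor, and let $\cH$ be its Hilbert space completion. An element $f=\sum f_{g,h}\,g\otimes h$ of $\cH$ is also a square-integrable function $f(\xi,\eta)$ of two independent copies of $\xi$. We call $f$ \emph{centered} if $f_{g,h}=0$ whenever $g=1$ or $h=1$. Define two cones of finite sums of squares, with $r_a\in\cB$:
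\[
\Se=\Big\{\sum_a r_a\circ r_a\Big\},\qquad\Sm=\Big\{\sum_a r_a\cdot r_a^\top\Big\}.
\]
A centered $f\in\cH$ is \emph{admissible} if $1+f$ lies in the closure of each cone. The two conditions are the limits of $\BX\geq0$ and $\BX\succeq0$. The threshold is
\begin{equation}\label{def:rho}
\rho_*=\rho_*(\mu)=\sup\{f_{e,e}:\ f\text{ is admissible}\}.
\end{equation}

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
In models {\rm(G)} and {\rm(ER)}, the following hold with probability tending to one as $n\to\infty$.
\begin{itemize}
\item[\rm(a)] If $\rho>\rho_*$, then $\bx\bx^\top$ is the unique maximizer of~\eqref{def:sdr}.
\item[\rm(b)] If $\rho<\rho_*$, then every maximizer $\BX$ of~\eqref{def:sdr} has $\ov(\BX)=o(1)$.
\item[\rm(c)] For every $\rho$, we have $\SDR(\BA,\BC)=(\max\{\rho,\rho_*\}+o(1))\,n^2$.
\end{itemize}
\end{theorem}

At $\rho=0$, part (c) says that the value of the SDR on independent inputs is $(\rho_*+o(1))n^2$. So $\rho/\rho_*$ is the signal-to-noise ratio described in the introduction.

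The optimum of~\eqref{def:qap} itself is $(\rho+o(1))n^2$. Indeed, for a fixed permutation the objective has mean at most $\rho n^2$, and it splits into three sums of independent subexponential terms. Bernstein's inequality then allows a union bound over all $n!$ permutations. Thus below the threshold the SDR has an integrality gap of $(\rho_*-\rho+o(1))n^2$, and no permutation solves it.

The second theorem shows that both phases occur.

\begin{theorem}\label{thm:main2}
In model {\rm(G)}, $1/\sqrt5\leq\rho_*\leq0.964$. In model {\rm(ER)}, $1/\sqrt5\leq\rho_*\leq0.995$ for every $p$.
\end{theorem}

\subsection{Examples}

\paragraph{Example: correlated Wigner model.} After rescaling, $\BC=\BA+\sigma\bm Z$ is model (G) with $\rho=(1+\sigma^2)^{-1/2}$. The SDR is exact for $\sigma<\sigma_*$ and has vanishing overlap for $\sigma>\sigma_*$, where
\[
\sigma_*=\sqrt{\rho_*^{-2}-1}\in[0.27,\,2].
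\]
This is consistent with the experiments in~\cite{L24}. Nothing changes if the matrices have Gaussian diagonal entries. These alter $\BC\BA$ and $\BC\otimes\BA$ by $o(n)$ in operator norm. They therefore alter every objective value by $o(n^2)$, and the expansion~\eqref{eq:expand} below by $o(n)\tau$.

\paragraph{Example: correlated Erd\H{o}s--R\'enyi graphs.} Adding a multiple of $\BJ-\I$ to $\BA$ or $\BC$ changes the objective of~\eqref{def:sdr} by a constant. Hence parts (a) and (b) apply directly to the adjacency matrices of two $G(n,p)$ graphs with edge correlation $\rho$. For every fixed $p$ and every $\rho>0.995$, the SDR finds the optimal matching and certifies its optimality.

\medskip
Several questions remain open. We have no closed form for $\rho_*$, and we expect that neither bound in Theorem~\ref{thm:main2} is tight. Part (b) does not rule out a rounding procedure that extracts the permutation from lower-order terms of the solution. We also do not treat $p\to0$.

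\section{Proof of Theorem~\ref{thm:main}}\label{s:proof}

We place the instances for all $n$ on one probability space and prove two statements.

\begin{proposition}\label{prop:upper}
Almost surely, uniformly over all feasible $\BX$,
\[
\lag\BC\otimes\BA,\BX-\bx\bx^\top\rag\leq(\rho_*-\rho+o(1))\,n^2\,(1-\ov(\BX)).
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
Almost surely, $\SDR(\BA,\BC)\geq(\rho_*-o(1))n^2$.
\end{proposition}

Put $d_n=(\log n)^{3/4}$, so that $(\log n)^{O(d_n)}=n^{o(1)}$. All networks that index matrices below have $O(d_n)$ edges, and there are $n^{o(1)}$ such networks. We write $\zeta\prec a$, or $\zeta=O_\prec(a)$, if $\|\zeta\|_{L^q}\leq n^{o(1)}a$ for each fixed $q$, uniformly over indices and networks. By Markov's inequality and Borel--Cantelli, polynomially many such variables are almost surely all at most $n^{0.01}a$ for large $n$.

We use hypercontractivity in the following form~\cite[Chapters 9--11]{OD14}: a polynomial $\zeta$ of degree $d$ in the entries of $\BA$ and $\BC$ satisfies $\|\zeta\|_{L^q}\leq(Kq)^{d/2}\|\zeta\|_{L^2}$ for $q\geq2$. When $d=O(d_n)$, it is therefore enough to check $\prec$ for $q=2$.

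\subsection{The two cones}

The \emph{size} of $g\otimes h$ is $|g|+|h|$. Let $z^{(d)}$ be the part of $z$ of size $d$. For $0<\theta<1$ put
\[
N_\theta z=\sum_d\theta^dz^{(d)},\qquad\|z\|_*=\sum_d(d+1)^3\|z^{(d)}\|.
\]
Then $\|N_\theta z\|_*\leq K_\theta\|z\|$ for a constant $K_\theta$.

\begin{lemma}\label{lem:cones}
Let $\Sigma$ be either $\Se$ or $\Sm$.
\begin{itemize}
\item[\rm(a)] The closure of $\Se$ is the set of almost surely nonnegative functions in $\cH$.
\item[\rm(b)] If $z=z^\top\in\cH$ and $\lag z,y\rag\geq0$ for all $y\in\Sigma$, then $z$ lies in the closure of $\Sigma$.
\item[\rm(c)] $N_\theta\Sigma\subseteq\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Polynomials are dense in $L^4$, so their squares are dense among nonnegative $L^2$ functions. This gives (a), and (b) for $\Se$.

The operator $N_\theta$ averages a function over the following random substitution, made independently in $\xi$ and $\eta$. A Gaussian variable $\xi_s$ becomes $\theta^{|s|}\xi_s+(1-\theta^{2|s|})^{1/2}\xi_s'$, with $\xi_s'$ a fresh Gaussian. In model (ER), $\xi_e$ is resampled with probability $1-\theta$. So $N_\theta(r\circ r)$ is an average of squares of polynomials from a finite-dimensional space. Such an average is a finite sum of squares, which gives (c) for $\Se$.

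We turn to $\Sm$. Left multiplication by a letter $a$ is the bounded operator $\ell_a+\ell_{a^\top}^*$, where $\ell_ag=ag$, and the letters generate $\cA$. The coefficient of $1$ is a trace $\tr$ with $\tr(z\cdot y^\top)=\lag z,y\rag$. So the complexification of $\cH$ is the $L^2$ space of a tracial von Neumann algebra in which $\cB+\mathrm i\cB$ is weakly dense. The positive cone of such a space is self-dual, and by Kaplansky's density theorem it is the closure of $\{r\cdot r^*:r\in\cB+\mathrm i\cB\}$; see~\cite{T}. The real part of $r\cdot r^*$ lies in $\Sm$, and its imaginary part changes sign under $\top$. Hence the element $z$ in (b) lies in the positive cone, and taking real parts gives (b).

Part (c) for $\Sm$ is the positivity of free second quantization~\cite{BKS97}, and we recall the argument. Add a primed copy $a'$ of each letter $a$, with $(a')^\top=(a^\top)'$. The map $\iota(a)=\theta^{|a|}a+(1-\theta^{2|a|})^{1/2}a'$ is an isometry that commutes with $\top$. Applied letter by letter, it therefore preserves the product~\eqref{def:free}. Let $\mathcal E$ send every word containing a primed letter to zero and fix the other words. Then $N_\theta=\mathcal E\iota\otimes\mathcal E\iota$.

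Each word is uniquely $gw$, where $g$ is unprimed and $w$ is empty or starts with a primed letter. By~\eqref{def:free},
\[
\mathcal E\big((g_1w_1)\cdot(g_2w_2)^\top\big)=\delta_{w_1w_2}\,g_1\cdot g_2^\top .
\]
Write $(\iota\otimes\iota)r=\sum_{w,\tilde w}r_{w,\tilde w}\cdot(w\otimes\tilde w)$ with $r_{w,\tilde w}\in\cB$. Then $N_\theta(r\cdot r^\top)=\sum r_{w,\tilde w}\cdot r_{w,\tilde w}^\top$.
\end{proof}

\subsection{Graph matrices and a norm bound}

By induction, every vertex of a network lies on a simple path between the terminals. This has two consequences.
\begin{itemize}
\item[(N1)] If one vertex is deleted, every remaining component contains a terminal.
\item[(N2)] If both terminals are deleted, every remaining component is adjacent to both of them.
\end{itemize}
The vertices that separate the terminals are the junctions between consecutive letters. The components in (N2) are the interiors of the strands other than $e$.

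Let $v(g)$ be the number of vertices of $g$. Let $\aut(g)$ be the number of vertex permutations that preserve $g$ and fix each terminal. A \emph{copy of $g$ from $i$ to $j$} is the image $\Gamma$ of $g$ under an injection of its vertices into $\{1,\dots,n\}$ that sends the source to $i$ and the sink to $j$. With $\Gamma_{uv}$ denoting edge multiplicities, set
\[
H_\Gamma(\BA)=\prod_{u<v}H_{\Gamma_{uv}}(A_{uv}),\qquad
\BM_g(\BA)_{ij}=\kappa_g\sum_{\Gamma}H_\Gamma(\BA),\qquad
\kappa_g=\sqrt{\frac{\aut(g)}{n^{v(g)-1}}}.
\]
The sum is over copies of $g$ from $i$ to $j$, and we extend $g\mapsto\BM_g$ linearly. Thus $\BM_1=\I$, $\BM_e=\BA/\sqrt n$ and $\BM_{g^\top}=\BM_g^\top$. For $g\in\cN$ the diagonal of $\BM_g$ vanishes, and orthonormality of the $H_\Gamma$ gives
\begin{equation}\label{eq:basic}
(\BM_g)_{ij}\prec n^{-1/2},\qquad\sum_j(\BM_g)_{ij}\prec1.
\end{equation}

Define a linear map $\BT$ on $\cB$ by $\BT(g\otimes h)=\BM_g(\BC)\otimes\BM_h(\BA)$. Each entry of this matrix is a sum over pairs of copies $(\Gamma,\Gamma')$. Define $\BW(g\otimes h)$ by keeping only the pairs that share at most one vertex. The maps $\BT$ and $\BW$ agree on $g\otimes1$ and on $1\otimes g$. Finally, for $i\neq j$ and a strand $s$, put $\xi^{ij}_s(\BA)=\sqrt n\,\BM_s(\BA)_{ij}$. The next lemma is proved in the appendix.

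\begin{lemma}[\bf Product rules]\label{lem:prod}
Let $|g|,|h|\leq d_n$.
\begin{itemize}
\item[\rm(a)] For $g\in\cN$ and $i\neq j$, we have $\sqrt n\,(\BM_g)_{ij}=g(\xi^{ij})+O_\prec(n^{-1/2})$.
\item[\rm(b)] The matrix $\BDelta_{g,h}=\BM_g\BM_h-\BM_{g\cdot h}$ has diagonal entries $O_\prec(n^{-1/2})$ and off-diagonal entries $O_\prec(n^{-1})$.
\item[\rm(c)] For $g,h\in\cN$ and $\{i,j\}\neq\{k,l\}$, the $(ik,jl)$ entry of $\BT(g\otimes h)-\BW(g\otimes h)$ is $O_\prec(n^{-3/2})$.
\end{itemize}
\end{lemma}

The following is our main estimate. It holds for every $\rho$, including $\rho=1$.

\begin{lemma}[\bf Norm bound]\label{lem:norm}
Let $m=\lceil\log^2n\rceil$, and let $z\in\cB$ be deterministic with all terms of size at most $d_n$. For large $n$,
\[
\big(\E\|\BW(z)\|^{2m}\big)^{1/2m}\leq2\|z\|_* .
\]
In particular, $\|\BW(z)\|\leq4\|z\|_*$ with probability at least $1-4^{-m}$.
\end{lemma}

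\begin{proof}
By the triangle inequality we may assume $z=z^{(d)}$ with $d\geq1$. Let $\cL\subset L^2$ be the space of polynomials of degree at most $D=dm$ in the entries of $\BA$ and $\BC$. Multiplication by $\BW(z)$ acts on $\RR^{n^2}$-valued polynomials. Let $\mathsf W$ be its compression to $\RR^{n^2}\otimes\cL$. Applying $m$ alternating factors $\BW(z)$ and $\BW(z)^\top$ to a constant vector never leaves this space. Therefore
\[
\E\|\BW(z)\|^{2m}\leq\E\Tr\big(\BW(z)^\top\BW(z)\big)^m\leq n^2\|\mathsf W\|^{2m}.
\]
Since $n^{1/m}\to1$, it suffices to prove $\|\mathsf W\|\leq((d+1)^3+o(1))\|z\|$.

\emph{States and moves.} For a simple graph $S$, viewed as a set of edges, let $L_S$ be the tensor product over $uv\in S$ of the spaces of mean-zero functions of $(A_{uv},C_{uv})$. Conditional expectations do not raise degrees, so $\cL$ is the orthogonal sum of the spaces $\cL\cap L_S$ with $|S|\leq D$. Thus $\mathsf W$ is a block matrix, with row states $\alpha=(i,k,S)$ and column states $\beta=(j,l,S')$.

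Take a copy $\Gamma$ of $g$ from $i$ to $j$ and a copy $\Gamma'$ of $h$ from $k$ to $l$ that share at most one vertex. Their edge sets are disjoint; let $E$ be the union. Multiplication by $H_\Gamma(\BC)H_{\Gamma'}(\BA)$ contributes to block $(\alpha,\beta)$ only if
\[
S\triangle S'\subseteq E\subseteq S\cup S'.
\]
In that case we call $(\alpha,\beta,\Gamma,\Gamma')$ a \emph{move}. Multiplication by one variable has norm $O(\sqrt D)$ on polynomials of degree $O(D)$. So the contribution of a move has norm at most $|z_{g,h}|\kappa_g\kappa_hD^{O(d)}$.

Let $V_\alpha$ consist of $i$, $k$ and the vertices of $S$, and define $V_\beta$ in the same way. Every vertex of the two copies lies in $V_\alpha\cup V_\beta$. Call such a vertex a \emph{pivot} if it lies in $V_\alpha\cap V_\beta$. Each edge of $E$ lies inside $V_\alpha$ or inside $V_\beta$, so any path in $\Gamma$ from $i$ to $j$ contains a pivot. Likewise $\Gamma'$ contains a pivot. If there are $b$ pivots and $c\in\{0,1\}$ shared vertices, then $b+c\geq2$.

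\emph{Moves with $b+c\geq3$.} Fix $g$, $h$, the number $a$ of vertices of the copies outside $V_\alpha$, and the number $a'$ outside $V_\beta$. There are $D^{O(d)}$ such choices, and
\[
a+a'=v(g)+v(h)-b-c\leq v(g)+v(h)-3.
\]
Each $\alpha$ occurs in at most $n^aD^{O(d)}$ of these moves, and each $\beta$ in at most $n^{a'}D^{O(d)}$. By the Schur test, their sum has norm at most
\[
|z_{g,h}|\,\kappa_g\kappa_h\,n^{(a+a')/2}D^{O(d)}\leq n^{-1/2}D^{O(d)}\|z\|.
\]
Since $D^{O(d)}=n^{o(1)}$, all these moves together contribute $o(1)\|z\|$.

\emph{Moves with $b+c=2$.} Now $\Gamma$ has exactly one pivot $u$, and $\Gamma'$ has exactly one pivot $u'$. A shared vertex, if there is one, is $u=u'$. Let $U_i$ and $U_j$ be the components of $i$ and $j$ in $\Gamma-u$, where the component of a deleted terminal is empty. They contain no pivot, so $U_i\subseteq V_\alpha\setminus V_\beta$ and $U_j\subseteq V_\beta\setminus V_\alpha$. By (N1) they cover $\Gamma-u$. The edges of $\Gamma$ that meet $U_i$ lie in $S\setminus S'$, and all its other edges lie in $S'\setminus S$. The same holds for $\Gamma'$, so $E=S\triangle S'$. Put $S_0=S\cap S'$, and call $(S_0,u,u')$ the \emph{label} of the move.

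We claim that each state occurs with at most $(d+1)^2$ labels. An edge of $S$ that meets $U_i$ is not in $S'$, so it lies in $E$. It belongs to $\Gamma$, because $U_i$ contains no shared vertex. Hence $U_i$ is also the component of $i$ in $S-u$. With the same fact for $\Gamma'$, this shows that $\alpha$, $u$ and $u'$ determine $S_0$. Moreover, a fixed breadth-first search of $S$ from $i$ visits only vertices of $U_i$ before it reaches $u$, and $|U_i|\leq d$. So there are at most $d+1$ choices for $u$, and likewise for $u'$. The argument for column states is symmetric, and the claim follows.

Now fix a label. A move with this label is determined by its two copies. Before compression to $\cL$, it acts as the identity on $L_{S_0}$, tensored with a rank-one operator of norm $|z_{g,h}|\kappa_g\kappa_h$. This operator removes the edge polynomials on $S'\setminus S_0$, creates those on $S\setminus S_0$, and changes the index $jl$ to $ik$.

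These rank-one operators are orthogonal in the Hilbert--Schmidt inner product. This is clear for moves with different states. Two moves with the same states have the same edge sets for $\Gamma$ and for $\Gamma'$, so they differ in some multiplicity, and the corresponding Hermite polynomials are orthogonal. The number of copies of $g$ through a given vertex is at most $v(g)/\kappa_g^2\leq(d+1)/\kappa_g^2$. So the sum $\mathsf W_\lambda$ of the moves with label $\lambda$ has norm at most $(d+1)\|z\|$.

Let $y_\lambda$ and $y'_\lambda$ be the restrictions of vectors $y$ and $y'$ to the row and column states that occur with $\lambda$. By the claim and Cauchy--Schwarz,
\[
\sum_\lambda|\lag y,\mathsf W_\lambda y'\rag|\leq(d+1)\|z\|\sum_\lambda\|y_\lambda\|\|y'_\lambda\|\leq(d+1)^3\|z\|\|y\|\|y'\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tail}
For each fixed strand $s$, almost surely $\max_{i\neq j}|\xi^{ij}_s|=O(\sqrt{\log n})$.
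\end{lemma}

\begin{proof}
This is clear for $s=e$. Otherwise repeat the preceding argument for multiplication by the scalar $\xi^{ij}_s$, with $m=\lceil\log n\rceil$ and $D=|s|m$. States are now graphs $S$, and their vertex sets are taken to include $i$ and $j$. By the Schur test, the moves with a pivot other than $i$ and $j$ contribute $o(1)$.

The interior of $s$ is connected and meets every edge. So in any other move, after exchanging $S$ and $S'$ if necessary, $S$ is obtained from $S'$ by adding a whole copy of $s$ whose interior is a component of $S-\{i,j\}$. There are $O(D)$ such moves for given $S$, and at most $n^{v(s)-2}$ for given $S'$. Each has norm $O(n^{-(v(s)-2)/2})$. The Schur test gives $\|\xi^{ij}_s\|_{L^{2m}}=O(\sqrt m)$. Markov's inequality and a union bound finish the proof.
\end{proof}

\subsection{Exactness above the threshold}

Let $\cY_n$ be the set of $n^2\times n^2$ matrices $\BY$ with $\BY\succeq0$, $\BY\geq0$ and $\Tr\BY=1$ that satisfy the following: $Y_{ik,jl}=0$ if $i=k$, if $j=l$, or if exactly one of $i=j$ and $k=l$ holds. Up to scale, the part of a feasible $\BX$ indexed by incorrect assignments is of this form.

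For $\BY\in\cY_n$, the two $n\times n$ matrices
\begin{equation}\label{eq:marg}
\Big(\sum_{k,l}Y_{ik,jl}\Big)_{i,j}\quad\text{and}\quad\Big(\sum_{i,j}Y_{ik,jl}\Big)_{k,l}
\end{equation}
are positive semidefinite with trace one. So the entries of $\BY$ sum to at most $n$. Also $\sum_{i,k}Y_{ik,ki}\leq\Tr\BY=1$. Suppose that the entries of a matrix $\BE$ are bounded in absolute value by $a$ at the positions $(ik,ik)$ and $(ik,ki)$, and by $b$ on the rest of the support of $\BY$. Then
\begin{equation}\label{eq:small}
|\lag\BE,\BY\rag|\leq2a+nb.
\end{equation}

\begin{lemma}\label{lem:Y}
Almost surely, $\max_{\BY\in\cY_n}\lag\BC\otimes\BA,\BY\rag\leq(\rho_*+o(1))n$.
\end{lemma}

\begin{proof}
Fix an outcome for which the preceding estimates hold eventually, for every fixed network and every $z\in\cB$ with rational coefficients. Let $\BY$ be a maximizer, and put $t_n(z)=\lag\BT(z),\BY\rag$. We must bound the limit superior of $t_n(e\otimes e)=\lag\BC\otimes\BA,\BY\rag/n$.

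We have $t_n(1)=1$, $t_n(z^\top)=t_n(z)$, and $t_n(g\otimes1)=t_n(1\otimes g)=0$ for $g\in\cN$. For centered $z$, Lemma~\ref{lem:prod}(c), \eqref{eq:basic} and~\eqref{eq:small} give $t_n(z)=\lag\BW(z),\BY\rag+o(1)$. So $|t_n(z)|\leq4\|z\|_*+o(1)$ by Lemma~\ref{lem:norm}. Pass to a subsequence that attains the limit superior and along which $t_n$ converges pointwise to a functional $t$. Its coefficients $t_{g,h}=t(g\otimes h)$ satisfy
\begin{equation}\label{eq:temp}
\|t^{(d)}\|\leq4(d+1)^3\qquad\text{for all }d.
\end{equation}

We first show that $t\geq0$ on $\Sm$. The difference $\BT(r)\BT(r)^\top-\BT(r\cdot r^\top)$ is a fixed linear combination of matrices of the forms $\BDelta\otimes\BM$, $\BM\otimes\BDelta$ and $\BDelta\otimes\BDelta$. By Lemma~\ref{lem:prod}(b), its diagonal entries are $O_\prec(n^{-1/2})$, and its entries with $i\neq j$ and $k\neq l$ are $O_\prec(n^{-3/2})$. By~\eqref{eq:small},
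\[
t(r\cdot r^\top)=\lim\,\lag\BT(r)\BT(r)^\top,\BY\rag\geq0.
\]

Next we show that $t\geq0$ on $\Se$. The functional
\[
t'_n(z)=\frac1n\sum_{i\neq j,\ k\neq l}Y_{ik,jl}\;z\big(\xi^{ij}(\BC),\xi^{kl}(\BA)\big)
\]
is nonnegative on $\Se$. For $g,h\in\cN$, Lemma~\ref{lem:prod}(a) gives $t'_n(g\otimes h)=t_n(g\otimes h)+o(1)$. Together with~\eqref{eq:marg} and Lemma~\ref{lem:norm}, it also gives
\[
|t'_n(g\otimes1)|\leq n^{-1/2}\|\BM_g(\BC)\|+o(1)=o(1),
\]
and the same holds for $1\otimes g$. Finally, $t'_n(1)\leq1$. Every $z\in\Se$ has $z_{1,1}=\E z\geq0$, so $t_n(z)\geq t'_n(z)-o(1)\geq-o(1)$.

By~\eqref{eq:temp}, $N_\theta t$ lies in $\cH$ for each $\theta<1$. It has the form $1+f$ with $f=f^\top$ centered. By Lemma~\ref{lem:cones}(c), $\lag N_\theta t,z\rag=t(N_\theta z)\geq0$ for $z$ in either cone. So $f$ is admissible by Lemma~\ref{lem:cones}(b), and $\theta^2t_{e,e}\leq\rho_*$. Now let $\theta\to1$.
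\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:upper}]
Let $\bv_{ik}$ be Gram vectors of $\BX$, and put $\bu_i=\sum_{k\neq i}\bv_{ik}=\bv_0-\bv_{ii}$. By~\eqref{eq:orth},
\[
\tau:=n(1-\ov(\BX))=\sum_{i\neq k}\|\bv_{ik}\|^2=\sum_i\|\bu_i\|^2 .
\]
We may assume $\tau>0$. Setting the rows and columns of $\BX$ with index $ii$ to zero leaves $\tau\BY$ for some $\BY\in\cY_n$. Write $\bv_{ik}=\delta_{ik}\bv_0+\bw_{ik}$, so that $\bw_{ii}=-\bu_i$ and $\bw_{ik}=\bv_{ik}$ for $i\neq k$. Then
\begin{equation}\label{eq:expand}
\lag\BC\otimes\BA,\BX-\bx\bx^\top\rag=2\sum_{i,k}(\BC\BA)_{ik}\lag\bv_0,\bw_{ik}\rag+\sum_{i,j,k,l}C_{ij}A_{kl}\lag\bw_{ik},\bw_{jl}\rag.
\end{equation}
We have $(\BC\BA)_{ik}=\rho n\delta_{ik}+O_\prec(\sqrt n)$. Also $\lag\bv_0,\bw_{ii}\rag=-\|\bu_i\|^2$, and $\lag\bv_0,\bw_{ik}\rag=\|\bv_{ik}\|^2$ for $i\neq k$. So the first term is $(-2\rho+o(1))n\tau$. The second term equals
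\begin{equation}\label{eq:three}
\tau\lag\BC\otimes\BA,\BY\rag+\sum_{i,j}C_{ij}A_{ij}\lag\bu_i,\bu_j\rag-2\sum_j\Big\lag\bu_j,\sum_{i\neq k}C_{ij}A_{kj}\bv_{ik}\Big\rag.
\end{equation}
By Lemma~\ref{lem:Y}, the first part of~\eqref{eq:three} is at most $(\rho_*+o(1))n\tau$. The matrix $\BC\circ\BA-\rho(\BJ-\I)$ has independent mean-zero entries above the diagonal, so its fourth trace moment shows that its norm is $O_\prec(n^{3/4})$. Hence the second part is at most $(\rho+o(1))n\tau$.

By Cauchy--Schwarz, the third part is at most $2\tau\lag\BE,\BY\rag^{1/2}$, where
\[
E_{ik,i'k'}=\sum_jC_{ij}A_{kj}C_{i'j}A_{k'j}.
\]
All entries of $\BE$ are $O_\prec(n)$. Consider a position in the support of $\BY$ with $i'k'\notin\{ik,ki\}$. Then $i$ or $k$ occurs only once among $i,k,i',k'$. The summands with $j\notin\{i,k,i',k'\}$ are therefore independent with mean zero, and the entry is $O_\prec(\sqrt n)$. By~\eqref{eq:small}, the third part is $O_\prec(n^{3/4})\tau$. Adding the four estimates gives $(\rho_*-\rho+o(1))n\tau$.
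\end{proof}

\subsection{Construction of a feasible point}

An admissible $f$ satisfies each positivity condition only as a limit. We will approximate it in one way for each condition, and then use Lemma~\ref{lem:norm} to join the two approximations.

\begin{proof}[\bf Proof of Proposition~\ref{prop:lower}]
Fix $\eps>0$. Choose an admissible $f$ and $\theta<1$ with $\theta^2f_{e,e}\geq\rho_*-\eps$.

\emph{Step 1: two approximations.} We claim that $f$ is an $L^2$ limit of centered trigonometric polynomials $f'$ in finitely many variables with $f'\geq-1-\eps$. Take a fine finite partition of the $\xi$-space into cells of positive probability that depend on finitely many variables. Let $\chi$ be the vector of indicators of the cells. Conditioning on this partition in both $\xi$ and $\eta$ approximates $1+f$ by $\chi(\xi)^\top Q\chi(\eta)$. The matrix $Q$ is entrywise nonnegative by Lemma~\ref{lem:cones}(a). Since $f$ is centered, both $Q\,\E\chi$ and $Q^\top\E\chi$ are all-ones vectors. Hence, for all $y,y'$ in the probability simplex,
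\[
(y-\E\chi)^\top Q\,(y'-\E\chi)=y^\top Qy'-1\geq-1.
\]
Approximate $\chi$ in $L^2$ by a continuous periodic map into the simplex. Then approximate that map uniformly by a trigonometric polynomial $\chi'$. The function $f'=(\chi'(\xi)-\E\chi')^\top Q(\chi'(\eta)-\E\chi')$ proves the claim. Since $\top$ only permutes the variables and $f=f^\top$, we may symmetrize and assume $f'=f'^\top$.

Also choose $\psi'\in\Sm$ close to $1+f$ in $\cH$. Put $\phi=N_\theta f'$ and $\psi=N_\theta\psi'$. By Lemma~\ref{lem:cones} and its proof, $\psi\in\Sm$ and $\phi$ is again a centered trigonometric polynomial. If the approximations are close enough in terms of $K_\theta$, then
\begin{equation}\label{eq:approx}
\phi\geq-1-\eps,\qquad\|1+\phi-\psi\|_*\leq\eps,\qquad\phi_{e,e}\geq\rho_*-2\eps.
\end{equation}

Let $\phi_n\in\cB$ be the centered part of the Taylor polynomial of $\phi$ of degree $k_n=\lceil(\log n)^{2/3}\rceil$. The Taylor term of degree $k$ has $L^2$ norm at most $(K/\sqrt k)^k$ and involves only sizes up to $Kk$. Hence $\|\phi_n-\phi\|_*\to0$, and for large $n$ all terms of $\phi_n$ have size at most $d_n$. Where the variables are $O(\sqrt{\log n})$, the Taylor remainder and its averages over $\xi$ or $\eta$ are at most $(K/\sqrt{k_n})^{k_n}$. So Lemmas~\ref{lem:prod}(a) and~\ref{lem:tail} give
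\begin{equation}\label{eq:entry}
n\,\BT(\phi_n)_{ik,jl}\geq-1-\eps-o(1)\qquad\text{for all }i\neq j,\ k\neq l.
\end{equation}

\emph{Step 2: removing the product errors.} Write $\psi=\sum_ar_a\cdot r_a^\top$, and let $\psi_0$ be the centered part of $\psi$. By~\eqref{eq:approx},
\[
\|\psi-\psi_0-1\|_*\leq\eps,\qquad\|\phi_n-\psi_0\|_*\leq\eps+o(1).
\]
Expanding $\sum_a\BT(r_a)\BT(r_a)^\top-\BT(\psi)$ produces finitely many matrices $\BDelta_{g,h}$. They have small entries, but they need not have small norm. Place those built from $\BA$ side by side in a matrix $\BD$ with $n$ rows. With $\lambda=n^{0.1}$, put
\[
\BR_A=(\I+\lambda\BD\BD^\top)^{-1}=\I-\BD\BG\BD^\top,\qquad\BG=\lambda(\I+\lambda\BD^\top\BD)^{-1}.
\]
Then $0\preceq\BR_A\preceq\I$, $\|\BR_A\BD\|\leq\lambda^{-1/2}$, $\|\BG\|\leq\lambda$ and $\|\BG\BD^\top\|\leq\lambda^{1/2}$.

The rows of $\BD$ have norm $O_\prec(n^{-1/2})$. For fixed $g$ we have $\|\BD^\top\BM_g\|_F\leq\|\BD\|_F\|\BM_g\|\prec1$. The column norms of $\BD^\top\BM_g$ are identically distributed, and its entries are polynomials of bounded degree. By hypercontractivity, these columns also have norm $O_\prec(n^{-1/2})$. The same holds with $g^\top$ in place of $g$. Therefore every entry of
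\[
\BR_A\BM_g\BR_A-\BM_g=-\BD\BG\BD^\top\BM_g-\BM_g\BD\BG\BD^\top+\BD\BG\BD^\top\BM_g\BD\BG\BD^\top
\]
is $O_\prec(n^{-0.9})$. For $g\in\cN$, let $\widetilde\BM_g(\BA)$ be $\BR_A\BM_g\BR_A$ with its diagonal set to zero. Removing the diagonal is a change of norm $o(1)$. Do the same for $\BC$, and put $\widetilde\BT(g\otimes h)=\widetilde\BM_g(\BC)\otimes\widetilde\BM_h(\BA)$.

Conjugate the inequality $\sum_a\BT(r_a)\BT(r_a)^\top\succeq0$ by $\BR_C\otimes\BR_A$. Every term containing a $\BDelta_{g,h}$ then has norm $o(1)$. Also $\BT(\psi-\psi_0)=\BW(\psi-\psi_0)\preceq(1+4\eps)\I$ by Lemma~\ref{lem:norm}. Hence
\begin{equation}\label{eq:psd}
\widetilde\BT(\psi_0)\succeq-(1+4\eps+o(1))\,\I.
\end{equation}

\emph{Step 3: one matrix with both properties.} Call a position $(ik,jl)$ \emph{exceptional} if $i\neq j$ and $\{i,j\}=\{k,l\}$. Let $\BE$ be the indicator matrix of these positions. It is the direct sum of $\BJ-\I$ and a symmetric permutation matrix, so $-\I\preceq\BE\preceq n\I$. Define
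\[
\BF=\widetilde\BT(\psi_0)+\BW(\phi_n-\psi_0)+n^{-0.9}\BE.
\]
This matrix is symmetric, and it vanishes where $i=j$ or $k=l$. By~\eqref{eq:psd} and Lemma~\ref{lem:norm}, $\BF\succeq-(1+9\eps)\I$ for large $n$, and $\|\BF\|=O(n^{0.1})$.

At exceptional positions, the entries of $n\BF$ are $n^{0.1}+O_\prec(1)$. At all other positions, Step~2 and Lemma~\ref{lem:prod}(c) give
\begin{equation}\label{eq:FT}
nF_{ik,jl}=n\,\BT(\phi_n)_{ik,jl}+O_\prec(n^{-0.4}).
\end{equation}
By~\eqref{eq:entry}, every entry of $n\BF$ is at least $-1-2\eps$. If three of the four indices are fixed, at most one position is exceptional. So by~\eqref{eq:basic}, the average of $nF_{ik,jl}$ over any one index is $O_\prec(n^{-0.4})$.

\emph{Step 4: the linear constraints.} Let $\BP=\I-\BJ/n$. For a matrix $\BM$ with zero diagonal, define
\[
\Lambda(\BM)=\BP(\BM-\diag(\bm\delta))\BP,\qquad\bm\delta=(\BP\circ\BP)^{-1}\diag(\BP\BM\BP).
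\]
Then $\Lambda(\BM)$ has zero diagonal and zero row and column sums. The inverse of $\BP\circ\BP=(1-2/n)\I+\BJ/n^2$ is bounded on $\ell^\infty$. Hence the entries of $\bm\delta$ and of $\Lambda(\BM)-\BM$ are at most $K$ times the largest absolute row or column average of $\BM$.

Apply $\Lambda$ to $\BF$ in the indices $(i,j)$, then in the indices $(k,l)$, and call the result $\BF'$. The entries of $n\BF'-n\BF$ are $O_\prec(n^{-0.4})$. In each application, the entries of $\bm\delta$ are $n\times n$ blocks of norm $O(\|\BF\|/\sqrt n)=o(1)$, because block row and column averages satisfy that bound. Thus $\BF'$ is within $o(1)$ in norm of $(\BP\otimes\BP)\BF(\BP\otimes\BP)$. It is symmetric and supported on the range of $\BP\otimes\BP$. Therefore
\[
\BF'\succeq-(1+10\eps)\,\BP\otimes\BP,\qquad nF'_{ik,jl}\geq-(1+10\eps).
\]

The average of $\VEC(\BPi)\VEC(\BPi)^\top$ over all permutations is the feasible point
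\[
\BX_0=\frac{\BJ\otimes\BJ}{n^2}+\frac{\BP\otimes\BP}{n-1}.
\]
Its entries with $i\neq j$ and $k\neq l$ equal $1/(n(n-1))$. So $\BX=\BX_0+\BF'/((1+10\eps)n)$ is positive semidefinite and nonnegative. It satisfies the linear constraints, because $\BF'$ vanishes where $i=j$ or $k=l$ and sums to zero over each index.

It remains to compute the objective. We have $\lag\BC\otimes\BA,\BX_0\rag\prec1$. By~\eqref{eq:FT} and Lemma~\ref{lem:prod}(b),
\begin{align*}
\frac1n\lag\BC\otimes\BA,\BF'\rag&=\sum_{g,h}(\phi_n)_{g,h}\Tr\big(\BM_e(\BC)\BM_g(\BC)\big)\Tr\big(\BM_e(\BA)\BM_h(\BA)\big)+o(n^2)\\
&=(\phi_{e,e}+o(1))\,n^2.
\end{align*}
Hence $\liminf\SDR(\BA,\BC)/n^2\geq(\rho_*-2\eps)/(1+10\eps)$. Now let $\eps\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
The objective at $\bx\bx^\top$ is $\lag\BC,\BA\rag=(\rho+o(1))n^2$, so the two propositions give (c). If $\rho>\rho_*$, Proposition~\ref{prop:upper} shows that every other feasible point is strictly worse, which is (a). If $\rho<\rho_*$, a maximizer satisfies
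\[
\rho_*-o(1)\leq\rho+(\rho_*-\rho)(1-\ov(\BX))+o(1),
\]
which gives (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:main2}}\label{s:proof2}

\subsection{Lower bound}

Define a functional on $\cB$ by $t(g\otimes h)=\delta_{gh}$. It is nonnegative on both cones, because
\[
t(r\circ r)=\E\,r(\xi,\xi)^2,\qquad t(r\cdot r^\top)=\Big\|\sum_{g,h}r_{g,h}\,g^\top\cdot h\Big\|^2.
\]
Take $\theta=5^{-1/4}$. By Lemma~\ref{lem:cones},
\[
f=N_\theta t-1=\sum_{g\in\cN}5^{-|g|/2}\,g\otimes g
\]
is admissible provided that $\sum_g5^{-|g|}<\infty$. In that case $\rho_*\geq f_{e,e}=1/\sqrt5$.

It is enough to check convergence in model (G), which has more networks. Let $a_d$ and $b_d$ be the sums of $5^{-|g|}$ over letters and over strands with at most $d$ edges. We show by induction that $a_d\leq1/3$ and $b_d\leq11/30$, starting from $a_1=b_1=1/5$. A strand other than $e$ is a word of at least two smaller letters. A letter other than $e$ is a multiset of at least two smaller strands. Therefore
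\begin{align*}
b_{d+1}&\leq\frac15+\frac{a_d^2}{1-a_d}\leq\frac{11}{30},\\
a_{d+1}&\leq\frac15+\prod_{|s|\leq d}\frac1{1-5^{-|s|}}-1-b_d\leq\frac54\exp\Big(\frac{25}{24}\Big(b_d-\frac15\Big)\Big)-\frac45-b_d .
\end{align*}
The last expression is increasing for $b_d\geq1/5$, and it is below $0.321$ at $b_d=11/30$. This closes the induction. Every network is a letter or a strand, so the series converges.

\subsection{Upper bound}

Let $f$ be admissible. By Lemma~\ref{lem:cones}(a), $1+f$ is the density of a coupling of $\xi$ and $\eta$. Write $\E_f$ for expectation under this coupling. For a function $\phi(\xi)$ with mean zero and variance one, put
\[
\delta(\phi)=\E_f(\phi(\xi)-\phi(\eta))^2=2-2\lag f,\phi\otimes\phi\rag.
\]
We need a lower bound on $\delta(e)=2-2f_{e,e}$.

The element $1+f$ is also a limit of sums $\sum_ar_a\cdot r_a^\top$. Let $\omega$ be a weak-$*$ limit point of the corresponding functionals $B\mapsto\sum_a\lag r_a,Br_a\rag$ on the bounded operators on $\cH$. Then $\omega$ is a state, and its value on left multiplication by $z\in\cB$ is $\lag1+f,z\rag$.

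Let $\phi=\phi^\top$ be a unit vector in the closed span of the letters, and let $\ell$ be the isometry $g\mapsto\phi g$. Put
\[
S=\ell+\ell^*,\qquad U=\ell-\ell^*,\qquad V=S\otimes1-1\otimes S,\qquad q(\phi)=\omega(\ell\ell^*\otimes1).
\]
Since $S$ is left multiplication by $\phi$, we have $\omega(S^2\otimes1)=1$ and $\omega(V^2)=\delta(\phi)$. A direct calculation gives
\[
[V,U\otimes1]=2(1-\ell\ell^*)\otimes1,\qquad U^*U=2+2\ell\ell^*-S^2.
\]
Apply Cauchy--Schwarz for $\omega$ to the two terms of the commutator. This yields
\begin{equation}\label{eq:unc}
\delta(\phi)\geq\frac{(1-q(\phi))^2}{1+2q(\phi)}.
\end{equation}
The right side decreases in $q(\phi)\in[0,1]$. If $\phi\perp e$, the isometries for $\phi$ and $e$ have orthogonal ranges, so $q(e)+q(\phi)\leq1$.

For a strand $s=s^\top$ whose variable is Gaussian, put
\[
\phi_s=\frac{|\xi_s|-\sqrt{2/\pi}}{\sqrt{1-2/\pi}}.
\]
Its Hermite expansion involves only parallel compositions of two or more copies of $s$. These are letters other than $e$, and they are fixed by $\top$. Since the absolute value is $1$-Lipschitz, $\delta(s)\geq0.36\,\delta(\phi_s)$.

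In model (G), take $s=e$. Either $q(e)\leq0.6$ or $q(\phi_s)\leq0.4$. By~\eqref{eq:unc},
\[
\delta(e)\geq\min\Big\{\frac{0.4^2}{2.2},\ 0.36\cdot\frac{0.6^2}{1.8}\Big\}=0.072.
\]
Hence $f_{e,e}\leq0.964$.

In model (ER), take $s=ee=e\cdot e-1$, the path of length two. Let $S$ and $V$ be the operators for $\phi=e$. Then $S^2\otimes1-1\otimes S^2=(S\otimes1+1\otimes S)V$ and $\|S\|\leq2$, so $\delta(s)\leq16\,\delta(e)$. Either $q(e)\leq0.83$ or $q(\phi_s)\leq0.17$. By~\eqref{eq:unc},
\[
\delta(e)\geq\min\Big\{\frac{0.17^2}{2.66},\ \frac{0.36}{16}\cdot\frac{0.83^2}{1.34}\Big\}>0.01.
\]
Hence $f_{e,e}\leq0.995$. \qed

\section*{Appendix}

\begin{proof}[\bf Proof of Lemma~\ref{lem:prod}]
Part (b) is trivial if $g=1$ or $h=1$. So consider $\BM_g(\BC)_{ij}\BM_h(\BA)_{kl}$ with $g,h\in\cN$, where we take $\BC=\BA$ for (a) and (b). In (a) and (c) all four indices are fixed. In (b) the indices $i$ and $l$ are fixed, and $j=k$ is summed.

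Expand the product as a sum over two copies. On each edge used by both copies, write the product of the two edge polynomials as its mean plus a mean-zero function, and expand again. Call the edge \emph{cancelled} if the mean is chosen. When $\BC=\BA$, this mean is $1$ if the two multiplicities agree, and $0$ otherwise. The \emph{pattern} of a term records which vertices of $g$ are identified with which vertices of $h$, and which edges are cancelled. There are $n^{o(1)}$ patterns.

Call a summed vertex \emph{dead} if all its edges are cancelled. A dead vertex and all its neighbors are shared by the two copies. Call a shared vertex an \emph{anchor} if it is neither dead nor a fixed terminal of both copies.

Each term has $L^2$ norm at most $n^{o(1)}$, and terms with different sets of uncancelled edges are orthogonal. That set determines, up to order, the labels of the summed vertices that are not dead. So, up to a factor $n^{o(1)}$, the $L^2$ norm of the sum over a pattern is bounded by a factor $n$ for each dead vertex and $\sqrt n$ for each other summed vertex. The normalization $\kappa_g\kappa_h$ supplies a factor $1/n$, and a factor $n^{-1/2}$ for each interior vertex of $g$ and each interior vertex of $h$. A pattern with $b$ anchors therefore contributes
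\[
O_\prec(n^{-1-b/2})\ \text{ in (a) and (c)},\qquad O_\prec(n^{-b/2})\ \text{ in (b)}.
\]

\emph{Part (c).} Suppose that $b=0$ and some vertex is dead. Then its whole component in the interior of $g$ is dead. By (N2) both terminals of $g$ are shared. They are not anchors, so $\{i,j\}=\{k,l\}$. Thus, when $\{i,j\}\neq\{k,l\}$, the copies in a pattern with $b=0$ share only common terminals, and there is at most one of these. Every pattern omitted from $\BW$ therefore has $b\geq1$.

\emph{Part (a).} Write $y_g=\sqrt n(\BM_g)_{ij}$ for $g\in\cN$, and put $y_1=1$. Take $(k,l)=(i,j)$ and $h=s$, where $s\neq e$ is a strand that occurs $\nu$ times in $g$. Let $g\pm s$ be the networks obtained by adding or removing one such strand. If $b=0$, then either the interiors of the copies are disjoint, or the copy of $s$ cancels one strand of $g$. Since $\aut(g+s)=(\nu+1)\aut(g)\aut(s)$, these two cases give
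\[
\xi^{ij}_s\,y_g=\sqrt{\nu+1}\,y_{g+s}+\sqrt\nu\,y_{g-s}+O_\prec(n^{-1/2}).
\]
This is the Hermite recursion. If $g$ consists of $\nu$ parallel edges, then $y_g=H_\nu(A_{ij})$ exactly. Starting from this case, we apply the recursion at most $d_n$ times. There are $n^{o(1)}$ resulting error terms. Each is multiplied by a coefficient of size at most $n^{o(1)}$ and by a product of variables $\xi^{ij}_s$ of total degree at most $d_n$ in $\BA$. Such a product is $O_\prec(1)$ by H\"older's inequality and hypercontractivity. This proves (a).

\emph{Part (b).} First let $i=l$. If $b=0$, then $j$ is dead. By (N1), each copy stays connected when $i$ is deleted, so all vertices other than $i$ are dead. The contribution vanishes unless $h=g^\top$, and in that case it is $1+O(n^{-1+o(1)})$. This matches the diagonal of $\BM_{g\cdot h}$.

Now let $i\neq l$. On a path from $j$ to $i$ in the first copy, the first vertex that is not dead is an anchor. So $b\geq1$, and only the patterns with a single anchor $u$ matter. In the first copy, the dead vertices form a union of components of $g-u$, and they do not include $i$. By (N1), they form the component of $j$, which is empty if $u=j$. The same holds in the second copy. Hence the pattern contributes only if $g=g'w$ and $h=w^\top h'$, where the two copies of $w$ coincide and cancel. What remains is a copy of $g'h'$ from $i$ to $l$.

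Each copy of $g'h'$ has $(1+O(n^{-1+o(1)}))/\kappa_w^2$ such extensions, and this number is the same for all copies. Since $\kappa$ is multiplicative under series composition, these patterns contribute $(\BM_{g'h'})_{il}+O_\prec(n^{-1})$. Summing over $w$ gives~\eqref{def:free}.
\end{proof}

\end{document}
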